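\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Lb}{\overline{\mathcal{L}}}
\newcommand{\CHh}{\widehat{\mathrm{CH}}}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The Hodge theory of arithmetic toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arithmetic standard conjectures of Gillet and Soul\'e for smooth projective toric schemes over rings of integers. The polarization is arbitrary: its metric need not be invariant under the torus, and it is not rescaled. We deduce a lower bound for the height of a primitive cohomology class.
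\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1994 Gillet and Soul\'e proposed analogues of Grothendieck's standard conjectures for arithmetic Chow groups \cite{GS2}. They predict that the first Chern class of a hermitian ample line bundle satisfies the hard Lefschetz theorem and the Hodge--Riemann bilinear relations. In the original statement one is free to choose the metric. Once Zhang had developed arithmetic ampleness \cite{Z1}, the conjectures were sharpened: they should hold for \emph{every} arithmetically ample hermitian line bundle. See \cite[\S5.3]{So} and \cite[Conjecture 1]{KT}.

For arithmetic surfaces this is the Hodge index theorem of Faltings and Hriljac \cite{Fa,Hr}. Moriwaki proved the Hodge index inequality for divisors in every dimension \cite{Mo}, and Yuan and Zhang extended it to adelic line bundles \cite{YZ}. Much less is known in higher codimension. K\"unnemann reduced the conjectures to Arakelov Chow groups and proved them for projective space \cite{Ku}. Kresch and Tamvakis treated the Grassmannian of lines with its invariant metric, by estimating Racah polynomials \cite{KT}. The relation with Beilinson's conjectures on height pairings is studied in \cite{Ta,Z3}.

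The work closest to ours is that of K\"unnemann and Maillot \cite{KM} and of Takeda \cite{Ta}. They proved the conjectures for schemes with a cellular decomposition, toric schemes among them, after multiplying the metric by a sufficiently small constant. This settles the original form of the conjectures for such schemes. It does not settle the sharp form. As Takeda points out, it is difficult to compare the constant required by the proof with the constant at which the bundle becomes arithmetically ample.

In this paper we prove the sharp form for all smooth projective toric schemes. As far as we know, it had not been established for all polarizations on any variety with a non-zero primitive class of codimension at least two. The smallest new examples of this kind include $\PP^2\times\PP^2$ and $(\PP^1)^4$.

Our argument has parallels with the proof of Soergel's conjecture by Elias and Williamson \cite{EW}, which builds on work of de Cataldo and Migliorini \cite{dCM}. Three principles appear in both, and in \S\ref{sec:HR} we follow \cite{EW} for the second:
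\begin{enumerate}
\item To show that an intersection form is non-degenerate, show that it is definite.
\item Deform the Lefschetz operator along a ray. At infinity the situation becomes a product with $\PP^1$, and the signs found there persist as long as hard Lefschetz holds.
\item To obtain hard Lefschetz along the ray, express the relevant form through other forms for which the Hodge--Riemann relations are already known.
\end{enumerate}
In (3) Elias and Williamson use Rouquier complexes in place of hyperplane sections. We also have to do without hyperplane sections: a small section for a general metric cuts out a variety on which the conjectures are unknown. Our replacement is to move the metric. The Hodge--Riemann relations at each point of the complex fibre show that the form we need is a monotone and \emph{convex} function of the metric. Convexity lets us compare an arbitrary metric with torus-invariant metrics at infinity, at the cost of some determinants. These determinants are controlled by the product formula.

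For the fundamental class, the last step is in the spirit of the bounds of Bost and Zhang for heights of semistable cycles \cite{Bo,Z2}. Their arguments use the Chow form. We know of no such polynomial attached to a primitive class of positive codimension, and so we work with the convex function directly.

\subsection{Results}\label{sec:results}

Let $K$ be a number field. Let $X$ be the toric scheme over $\OK$ defined by a smooth projective fan of dimension $n\ge1$, and let $Y$ be the complex toric manifold defined by the same fan. We write $\CHh^p(X)_\R$ for the real arithmetic Chow groups of \cite{GS2}. We normalize the degree on $\CHh^{n+1}(X)_\R$ by
\[
\deg:=\frac{2}{[K:\Q]}\,\widehat{\deg}.
\]

All metrics are smooth and invariant under complex conjugation. We call a hermitian line bundle $\Lb$ on $X$ \emph{K\"ahler} if $\LL$ is ample and the curvature form is positive definite. We call it a \emph{polarization} if, in addition, some positive power of $\LL$ has global sections of supremum norm at most $1$ with no common zero on $X_K$. Every arithmetically ample bundle is a polarization, since for such a bundle $H^0(X,\LL^m)$ is generated by sections of norm less than $1$ when $m\gg0$ \cite{Z1}. We write $L=\widehat c_1(\Lb)$.

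\begin{thm}[Hard Lefschetz]\label{thm:HL}
Let $\Lb$ be a polarization of $X$ and let $2p\le n+1$. Then
\[
L^{n+1-2p}:\CHh^p(X)_\R\longrightarrow\CHh^{n+1-p}(X)_\R
\]
is an isomorphism.
\end{thm}

\begin{thm}[Hodge--Riemann bilinear relations]\label{thm:HR}
Let $\Lb$ be a polarization of $X$ and let $2p\le n+1$. If $0\ne x\in\CHh^p(X)_\R$ and $L^{n+2-2p}x=0$, then
\[
(-1)^p\deg(x^2L^{n+1-2p})>0.
\]
\end{thm}

Both theorems come from one inequality. Let $\Lb$ be K\"ahler, and let $\ell\in H^2(Y,\R)$ be its Chern class. Fix $p$ with $2p\le n$, and put
\[
k:=n+1-2p.
\]
A class $\alpha\in H^{2p}(Y,\R)$ is \emph{primitive} if $\ell^k\alpha=0$. It has a lift $x\in\CHh^p(X)_\R$ whose curvature is harmonic for the curvature form of $\Lb$. We set
\[
Q(\alpha):=(-1)^p\int_Y\alpha^2\ell^{k-1},\qquad h(\alpha;\Lb):=(-1)^p\deg(x^2L^k).
\]
The form $Q$ is positive definite by classical Hodge theory. The number $h(\alpha;\Lb)$ does not depend on $x$, and we call it the \emph{height} of $\alpha$. It is essentially the quantity studied in \cite[Theorem 2]{KT}.

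Let $e(\Lb)$ be the infimum of the heights $2\,\widehat{\deg}(\Lb|_P)/[K(P):\Q]$ of the algebraic points $P$ of $X$.

\begin{thm}[Height inequality]\label{thm:height}
For every K\"ahler $\Lb$ and every primitive class $\alpha$ we have
\[
h(\alpha;\Lb)\ge k\,e(\Lb)\,Q(\alpha).
\]
\end{thm}

For $\alpha=1$ this is the lower bound for the height of $X$ in terms of the heights of its points that follows from Zhang's theorem on successive minima \cite[\S5]{Z1}.

\subsection{Outline of the proof}

\subsubsection{Setup}
For a smooth function $u$ on $X(\C)$, let $\Lb(u)$ denote $\LL$ with its metric multiplied by $e^{-u/2}$. We use the following abbreviations:
\begin{align*}
hL(\Lb)&:\ \text{the conclusion of Theorem \ref{thm:HL} holds for all $p$;}\\
HR(\Lb)&:\ \text{the conclusions of Theorems \ref{thm:HL} and \ref{thm:HR} hold for all $p$;}\\
Pos(\Lb)&:\ \text{$h(\alpha;\Lb)>0$ for every non-zero primitive class $\alpha$.}
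\end{align*}

\subsubsection{Deforming the Lefschetz operator}
For constants $\zeta\ge0$ consider the bundles $\Lb(\zeta)$. We have $HR(\Lb(\zeta))$ for $\zeta\gg0$, and $Pos(\Lb)$ gives $hL(\Lb(\zeta))$ for every $\zeta\ge0$. Since signatures cannot jump, we obtain in \S\ref{sec:HR}:
\begin{equation}\label{eq:core}
Pos(\Lb)\ \text{ implies }\ HR(\Lb).
\end{equation}

\subsubsection{From the height to a convex function}
It is enough to bound $h$ from below for Fubini--Study metrics. At each archimedean place such a metric is given by a positive definite matrix $G$, whose rows and columns are indexed by monomials. The height is the average over the places of a single function $F(G)$. The convexity theorem of \S\ref{sec:convex} shows that $F$ is increasing, and convex along geodesics.

\subsubsection{Structure of the proof}
The squaring map of the torus gives $F(G^2)\le2F(G)$ for diagonal $G$. From this and convexity we deduce that
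\begin{equation}\label{eq:minors}
F(G)\ge\sum_jc_j\log\det G_{B_j}\qquad\text{for all }G,
\end{equation}
where the $c_j$ are non-negative constants and the $G_{B_j}$ are certain principal submatrices. If the metric is defined by integral sections, then the sum of each $\log\det G_{B_j}$ over the places is non-negative. This gives $h\ge0$, and a perturbation gives $Pos(\Lb)$. These steps occupy \S\ref{sec:HL}.

\subsection{Note to the reader}
We use the formal properties of arithmetic Chow rings \cite{GS1,GS2}, K\"unnemann's reduction (Theorem \ref{thm:Ku}), and standard facts on K\"ahler manifolds and toric varieties \cite{Vo,Fu}. The convexity theorem holds for every compact K\"ahler manifold without odd cohomology. The torus is essential in \S\ref{sec:HL}, and we make no claim about other varieties, or about other integral models of a toric variety.

\section{Lefschetz operators}\label{sec:lla}

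Let $V=\bigoplus_{p=0}^dV^p$ be a finite dimensional real vector space with a symmetric form which pairs $V^p$ perfectly with $V^{d-p}$. Let $L$ be a self-adjoint operator of degree one. We say that \emph{hard Lefschetz} holds if $L^{d-2p}:V^p\to V^{d-p}$ is bijective whenever $2p\le d$. We say that the \emph{Hodge--Riemann relations} hold if, moreover, $(-1)^p\langle x,L^{d-2p}x\rangle$ is positive definite on $P^p:=V^p\cap\ker L^{d-2p+1}$.

The next lemma is \cite[Lemma 2.1]{EW}, except that the form is also allowed to vary.

\begin{lem}\label{lem:family}
Suppose that the form and the operator depend continuously on a parameter in an interval, and that hard Lefschetz holds throughout. If the Hodge--Riemann relations hold for one value of the parameter, they hold for all values.
\end{lem}

\begin{proof}
The forms $\langle x,L^{d-2p}y\rangle$ on $V^p$ are non-degenerate, so their signatures are constant. The decomposition $V^p=P^p\oplus LV^{p-1}$ is orthogonal, and $L:V^{p-1}\to LV^{p-1}$ is an isometry. Hence the dimension and signature of $P^p$ are constant.
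\end{proof}

Now let $(Y,\omega)$ be a compact K\"ahler manifold of dimension $n$. We write $A^{r,s}$ for the smooth complex $(r,s)$-forms, put $dd^c=\frac{i}{2\pi}\partial\db$, and often omit wedge signs. A form $\xi$ of type $(r,s)$ and degree $d=r+s\le n$ is \emph{primitive} if $\xi\omega^{n-d+1}=0$. In that case the pointwise Hodge--Riemann relations state that
\[
i^{r-s}(-1)^{d(d-1)/2}\,\xi\bar\xi\omega^{n-d}=c\,|\xi|^2\omega^n,
\]
with $c=c(n,d)>0$. We need two cases. For $2p\le n$ and $k=n+1-2p$,
\begin{align}
(-1)^p\,\theta^2\omega^{k-1}&=c\,|\theta|^2\omega^n&&\text{if $\theta\in A^{p,p}$ is real and $\theta\omega^k=0$,}\label{eq:ptheta}\\
(-1)^p\,i\beta\bar\beta\omega^{k}&\ge0&&\text{if $\beta\in A^{p-1,p}$ and $\beta\omega^{k+1}=0$.}\label{eq:pbeta}
\end{align}

Put $E^{r,s}:=\partial\db A^{r-1,s-1}$. By the $\partial\db$-lemma this is the space of exact $(r,s)$-forms. It satisfies a hard Lefschetz theorem as if $Y$ had dimension $n+1$. For $r=s$ this is due to K\"unnemann (see \cite[\S1.2]{Z3}), and the estimate in the proof is of the kind used in \cite{DN}.

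\begin{lem}\label{lem:exact}
If $j=n+1-r-s\ge1$, then $\omega^j:E^{r,s}\to E^{r+j,s+j}$ is bijective.
\end{lem}

\begin{proof}
Write $\xi\in E^{r,s}$ as $\xi_0+\omega\xi_1$ with $\xi_0$ primitive. Then $\omega^j\xi=\omega^{j+1}\xi_1$, so $|\xi_1|\le C|\omega^j\xi|$ by pointwise hard Lefschetz. By Stokes' theorem,
\[
0=\int\xi\bar\xi\omega^{j-1}=\int\xi_0\bar\xi_0\omega^{j-1}+\int\xi_1\bar\xi_1\omega^{j+1}.
\]
The pointwise Hodge--Riemann relations now bound the $L^2$-norm of $\xi_0$ by a multiple of that of $\xi_1$. Therefore
\begin{equation}\label{eq:L2}
\|\xi\|_{L^2}\le C'\|\omega^j\xi\|_{L^2}.
\end{equation}
In particular the map is injective.

The Laplacian commutes with $\omega$ and with $\partial\db$. Use a subscript $\kappa$ for its eigenspaces. The pairing $\int\xi\wedge\xi'$ between $A_\kappa^{r,s}$ and $A_\kappa^{n-r,n-s}$ is perfect. Under these pairings the maps
\[
\partial\db:A_\kappa^{r-1,s-1}\to A_\kappa^{r,s}\qquad\text{and}\qquad\partial\db:A_\kappa^{n-r,n-s}\to A_\kappa^{n+1-r,n+1-s}
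\]
are transposes up to sign, so they have the same rank. Conjugating, we get $\dim E_\kappa^{r,s}=\dim E_\kappa^{r+j,s+j}$. Thus $\omega^j$ is bijective on each eigenspace.

Finally, expand an element of $E^{r+j,s+j}$ in eigenforms and take preimages term by term. By \eqref{eq:L2} the resulting series converges in $C^\infty$. Its sum is closed and orthogonal to the harmonic forms, so it lies in $E^{r,s}$.
\end{proof}

\section{Arithmetic Chow groups of toric schemes}\label{sec:background}

\subsection{The arithmetic Chow ring}
We return to the notation of \S\ref{sec:results} and put $H^p:=H^{2p}(Y,\R)$. The ring $H=\bigoplus H^p$ is generated by invariant divisors, and $Y$ has no odd cohomology. The scheme $X$ has a decomposition into affine spaces over $\OK$, and the class group of $K$ is finite. It follows that $\mathrm{CH}^p(X)_\R\cong H^p$ for every $p$; see \cite{KM,Ta}.

The manifold $X(\C)$ is a disjoint union of copies of $Y$, one for each embedding $\sigma:K\to\C$. A $(p,p)$-form on $X(\C)$ will mean a real form $\eta=(\eta_\sigma)$ on which complex conjugation acts by $(-1)^p$. We have ring homomorphisms $\cl$ and $\curv$ from $\CHh^*(X)_\R$ onto $H$ and to the closed forms, respectively. Each component of $\curv(x)$ represents $\cl(x)$. The kernel of $\cl$ in degree $p$ consists of the classes $a(\eta)$, where $\eta$ is a $(p-1,p-1)$-form, and $a$ vanishes on $\operatorname{im}\partial+\operatorname{im}\db$. We have
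\begin{equation}\label{eq:rules}
\curv a(\eta)=dd^c\eta,\qquad a(\eta)\,x=a(\eta\curv x),\qquad\widehat c_1(\Lb(u))=L+a(u).
\end{equation}
Since $H^{n+1}=0$, every class of degree $n+1$ has the form $a(\eta)$, and
\begin{equation}\label{eq:deg}
\deg a(\eta)=\frac1{[K:\Q]}\sum_\sigma\int_Y\eta_\sigma.
\end{equation}
Put $\e:=a(1)$. Then $\e^2=0$, and $\e x$ depends only on $\gamma=\cl(x)$. We denote it by $\e\gamma$. For $\gamma\in H^n$ we have $\deg(\e\gamma)=\int_Y\gamma$.

\subsection{Arakelov Chow groups}
Fix a K\"ahler $\Lb$. Let $M^p\subset\CHh^p(X)_\R$ be the subspace of classes whose curvature is harmonic for the K\"ahler form $\curv L$. The space $M=\bigoplus M^p$ is stable under $L$ and $\e$. It does not change if we replace $\Lb$ by $\Lb(\zeta)$ with $\zeta$ constant.

\begin{thm}[K\"unnemann \cite{Ku}; see also {\cite[Theorem 2.1]{Ta}}]\label{thm:Ku}
If the conclusions of Theorems \ref{thm:HL} and \ref{thm:HR} hold with the groups $M^p$ in place of $\CHh^p(X)_\R$, then they hold as stated.
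\end{thm}

The following description of $M$ is also known \cite{KM,Ta}.

\begin{lem}\label{lem:sequence}
The sequence $0\to H^{p-1}\xrightarrow{\ \e\ }M^p\xrightarrow{\ \cl\ }H^p\to0$ is exact, and $\deg(xy)$ pairs $M^p$ perfectly with $M^{n+1-p}$.
\end{lem}

\begin{proof}
By the $\partial\db$-lemma, the curvature of any class can be made harmonic by adding some $a(\eta)$. Thus $\cl$ is onto. If $a(\eta)\in M^p$, then $dd^c\eta$ is harmonic and exact, hence zero, and we may take $\eta$ to be harmonic. Then $a(\eta)$ is a sum of products $a(c)y$, with $y\in M^{p-1}$ and $c$ a locally constant function. The class $a(c)$ comes from $\CHh^1(\Spec\OK)_\R$, which is spanned by $\e$ by Dirichlet's unit theorem. So $a(\eta)\in\e H^{p-1}$. The remaining assertions follow from the formula $\deg(\e\gamma\cdot y)=\int_Y\gamma\cl(y)$ and Poincar\'e duality.
\end{proof}

\subsection{The height of a primitive class}
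Let $\alpha\in H^p$ be primitive. Two lifts of $\alpha$ to $M^p$ differ by some $\e\gamma$. For either lift $x$ we have $\deg(\e\gamma\,xL^k)=\int_Y\gamma\alpha\ell^k=0$. Hence $h(\alpha;\Lb)$ is well defined. For a constant $\zeta$ and an integer $m\ge1$ we have
\begin{equation}\label{eq:scale}
h(\alpha;\Lb(\zeta))=h(\alpha;\Lb)+\zeta kQ(\alpha),\qquad h(\alpha;\Lb^m)=m^kh(\alpha;\Lb).
\end{equation}

\section{The convexity theorem}\label{sec:convex}

In this section $(Y,\omega_0)$ is a compact K\"ahler manifold of dimension $n$ without odd cohomology. We fix $p$ with $2p\le n$ and a primitive class $\alpha\in H^{p,p}(Y,\R)$.

A \emph{potential} is a smooth real function $u$ such that $\omega_u:=\omega_0+dd^cu$ is K\"ahler. Let $\theta_u$ be the $\omega_u$-harmonic representative of $\alpha$. The form $\theta_u\omega_u^k$ is harmonic and exact, so
\begin{equation}\label{eq:prim}
\theta_u\,\omega_u^k=0.
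\end{equation}
By \eqref{eq:ptheta},
\[
\mu_u:=(-1)^p\,\theta_u^2\,\omega_u^{k-1}
\]
is a positive measure of total mass $Q(\alpha)$.

\begin{thm}[Convexity theorem]\label{thm:convex}
There is a unique function $I$ on potentials such that $I(0)=0$ and
\begin{equation}\label{eq:dI}
\frac{d}{dt}I(u_t)=k\int_Y\dot u_t\,\mu_{u_t}
\end{equation}
along every smooth path. It has the following properties.
\begin{enumerate}
\item If $u\le u'$ then $I(u)\le I(u')$, and $I(u+c)=I(u)+ckQ(\alpha)$ for constant $c$.
\item Let $u_t$ be a smooth path of potentials, $t\in\R$. Define a function $\tilde u$ on $Y\times\C$ by $\tilde u(y,\tau)=u_{\tau+\bar\tau}(y)$. If $\omega_0+dd^c\tilde u\ge0$, then $t\mapsto I(u_t)$ is convex.
\end{enumerate}
\end{thm}

For $p=0$ the function $I$ is the Monge--Amp\`ere energy, and (2) is familiar from K\"ahler geometry (see, for example, \cite{Do}). The term involving $\beta$ in the proof below is akin to the semipositive curvature of biextension metrics \cite{Ha}.

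\begin{proof}
Let $\eta$ be a real $(p-1,p-1)$-form and $u$ a real function. Put $\theta=\theta_0+dd^c\eta$, $\omega=\omega_0+dd^cu$ and $S=\sum_{j=0}^{k-1}\omega_0^j\omega^{k-1-j}$. Define
\begin{equation}\label{eq:E}
\begin{aligned}
\mathcal E(\eta,u)&:=\int_Y\eta(\theta_0+\theta)\omega^k+\int_Yu\,\theta_0^2S\\
&\phantom{:}=\int_Y\eta(\theta_0+\theta)\omega_0^k+\int_Yu\,\theta^2S.
\end{aligned}
\end{equation}
The two lines agree by Stokes' theorem, because $\omega^k-\omega_0^k=dd^cu\wedge S$. Varying $\eta$ in the first line and $u$ in the second, and integrating by parts, we find
\begin{equation}\label{eq:dE}
\delta\mathcal E=2\int_Y\delta\eta\;\theta\omega^k+k\int_Y\delta u\;\theta^2\omega^{k-1}.
\end{equation}

For a potential $u$, choose $\eta_u$ with $\theta_u=\theta_0+dd^c\eta_u$, and set $I(u):=(-1)^p\mathcal E(\eta_u,u)$. By \eqref{eq:prim} the first term of \eqref{eq:dE} vanishes when $\theta=\theta_u$. So $I(u)$ does not depend on the choice of $\eta_u$. In a smooth family of potentials $\theta_u$ varies smoothly, because the dimension of the space of harmonic forms is constant. Using the Green operator of $\omega_0$, we may choose $\eta_u$ to vary smoothly too. Now \eqref{eq:dE} gives \eqref{eq:dI}. Uniqueness and (1) follow by integrating along line segments.

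We prove (2) in three steps. Put $\Omega=\omega_0+dd^c\tilde u$, and let $\pi:Y\times\C\to\C$ be the projection.

\emph{Step 1: the second derivative is a fibre integral.} Let $\tilde\eta$ be any smooth real $(p-1,p-1)$-form on $Y\times\C$ whose restriction to the fibre over $\tau$ is $\eta_{u_t}$, where $t=\tau+\bar\tau$. Put $\Theta=\theta_0+dd^c\tilde\eta$. The form $\theta_0^2\omega_0^k$ vanishes for degree reasons, so
\[
\Theta^2\Omega^k=dd^c\Bigl(\tilde\eta(\theta_0+\Theta)\Omega^k+\tilde u\,\theta_0^2\sum_{j=0}^{k-1}\omega_0^j\Omega^{k-1-j}\Bigr).
\]
Integrating along the fibres gives
\begin{equation}\label{eq:fibre}
dd^c\bigl(I(u_{\tau+\bar\tau})\bigr)=(-1)^p\,\pi_*(\Theta^2\Omega^k).
\end{equation}
We must show that this is non-negative at a given point $\tau_0$. We are free to choose $\tilde\eta$ depending on $\tau_0$.

\emph{Step 2: the integrand.} Along the fibre over $\tau_0$, split the tangent bundle of $Y\times\C$ into $TY$ and its $\Omega$-orthogonal complement. Write $\omega$ and $\theta$ for the restrictions of $\Omega$ and $\Theta$ to this fibre. In the splitting,
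\begin{align*}
\Omega&=\omega+b\;i\,d\tau\,d\bar\tau,\\
\Theta&=\theta+d\tau\wedge\beta+d\bar\tau\wedge\bar\beta+i\,d\tau\,d\bar\tau\wedge\gamma,
\end{align*}
where $b\ge0$ is a function, $\beta\in A^{p-1,p}$ and $\gamma\in A^{p-1,p-1}$. Expanding, we obtain
\begin{equation}\label{eq:integrand}
\Theta^2\Omega^k=i\,d\tau\,d\bar\tau\wedge\bigl(kb\,\theta^2\omega^{k-1}+2\gamma\,\theta\omega^k+2i\beta\bar\beta\,\omega^k\bigr).
\end{equation}
The middle term vanishes by \eqref{eq:prim}, and the first has sign $(-1)^p$ by \eqref{eq:ptheta}. By \eqref{eq:pbeta} the last term also has sign $(-1)^p$, provided that $\beta\omega^{k+1}=0$. For $p\le1$ this proviso holds for degree reasons.

\emph{Step 3: making $\beta$ primitive.} Let $p\ge2$. The form $\Psi=\Theta\Omega^k$ is closed, and by \eqref{eq:prim} it restricts to zero on every fibre. In product coordinates it is therefore
\[
\Psi=d\tau\wedge\psi+d\bar\tau\wedge\bar\psi+d\tau\,d\bar\tau\wedge\psi',
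\]
and $d\Psi=0$ implies that $\psi$ is closed on each fibre. We recover $\psi$ by contracting $\Psi$ with any lift of $\partial/\partial\tau$ and restricting to the fibre. Using the $\Omega$-orthogonal lift, we find $\psi=\beta\omega^k$ over $\tau_0$.

Thus $\beta\omega^{k+1}$ is closed. It has odd degree, so it is exact. Lemma \ref{lem:exact}, with $(r,s)=(p-1,p)$ and $j=k+1$, gives $\nu\in A^{p-2,p-1}$ such that
\[
(\beta+dd^c\nu)\,\omega^{k+1}=0.
\]
Add $d\tau\wedge\nu+d\bar\tau\wedge\bar\nu$ to $\tilde\eta$. This does not change the restrictions of $\tilde\eta$ to the fibres. It leaves $\theta$ unchanged and replaces $\beta$ by $\beta+dd^c\nu$. For this choice of $\tilde\eta$, formula \eqref{eq:integrand} shows that \eqref{eq:fibre} is non-negative at $\tau_0$.
\end{proof}

We now return to the toric scheme $X$.

\begin{prop}\label{prop:change}
Suppose that $\Lb$ and $\Lb(u)$ are K\"ahler, and let $\alpha$ be primitive. Let $I_\sigma$ be the function of Theorem \ref{thm:convex} for the K\"ahler form $(\curv L)_\sigma$. Then
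\[
h(\alpha;\Lb(u))=h(\alpha;\Lb)+\frac1{[K:\Q]}\sum_\sigma I_\sigma(u_\sigma).
\]
In particular $h(\alpha;\Lb(u))\ge h(\alpha;\Lb)$ if $u\ge0$. The inequality is strict if moreover $\alpha\ne0$ and $u>0$ on a dense set.
\end{prop}

\begin{proof}
Let $x$ and $x'=x+a(\eta)$ be lifts of $\alpha$ whose curvatures $\theta_0$ and $\theta$ are harmonic for $\Lb$ and $\Lb(u)$ respectively. Put $L'=L+a(u)$. In the notation of \eqref{eq:E}, the rules \eqref{eq:rules} give
\[
x'^2L'^k-x^2L^k=(x'^2-x^2)L'^k+x^2(L'^k-L^k)=a\bigl(\eta(\theta_0+\theta)\omega^k+u\,\theta_0^2S\bigr).
\]
Now apply \eqref{eq:deg}. The last two assertions follow from \eqref{eq:dI} for the path $tu$.
\end{proof}

\section{Hodge--Riemann bilinear relations}\label{sec:HR}

In this section we prove \eqref{eq:core}. Fix a K\"ahler $\Lb$, and consider the operators
\[
L_\zeta:=\widehat c_1(\Lb(\zeta))=L+\zeta\e
\]
on $M$. The first result is due to K\"unnemann--Maillot and Takeda \cite{KM,Ta}. We give a proof along the lines of \cite[\S5]{EW}.

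\begin{prop}\label{prop:infinity}
For $\zeta\gg0$ the operator $L_\zeta$ satisfies hard Lefschetz and the Hodge--Riemann relations on $M$.
\end{prop}

\begin{proof}
Choose a graded linear section $s:H\to M$ of $\cl$. By Lemma \ref{lem:sequence} we have $M=s(H)\oplus\e H$, and $Ls(\gamma)=s(\ell\gamma)+\e U\gamma$ for some operator $U$ on $H$. Let $\delta_\zeta$ act as the identity on $s(H)$ and as $\zeta$ on $\e H$. Then
\[
\delta_\zeta^{-1}L_\zeta\delta_\zeta\bigl(s(\gamma)+\e\gamma'\bigr)=s(\ell\gamma)+\e\bigl(\gamma+\ell\gamma'+\zeta^{-1}U\gamma\bigr).
\]
For $x_j=s(\gamma_j)+\e\gamma_j'$ in complementary degrees, we also have
\[
\zeta^{-1}\deg(\delta_\zeta x_1\cdot\delta_\zeta x_2)=\int_Y(\gamma_1\gamma_2'+\gamma_1'\gamma_2)+\zeta^{-1}\deg\bigl(s(\gamma_1)s(\gamma_2)\bigr).
\]
As $\zeta\to\infty$, these converge to the operator $\ell+\e$ and the Poincar\'e pairing on $H\otimes\R[\e]/(\e^2)$. This is the cohomology of $Y\times\PP^1$ with a K\"ahler class, so the limit satisfies hard Lefschetz and the Hodge--Riemann relations. Hard Lefschetz is an open condition, and Lemma \ref{lem:family} finishes the proof.
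\end{proof}

\begin{prop}\label{prop:ray}
If $Pos(\Lb)$ holds, then $L_\zeta$ satisfies hard Lefschetz on $M$ for all $\zeta\ge0$.
\end{prop}

\begin{proof}
There is nothing to prove when $2p=n+1$, so let $2p\le n$. By Lemma \ref{lem:sequence} it suffices to show that $L_\zeta^k$ is injective on $M^p$. Suppose that $L_\zeta^kx=0$. Then $\alpha=\cl(x)$ is primitive, and by \eqref{eq:scale}
\[
0=(-1)^p\deg(x^2L_\zeta^k)=h(\alpha;\Lb)+\zeta kQ(\alpha).
\]
Hence $\alpha=0$, and $x=\e\gamma$ with $\gamma\in H^{p-1}$ and $\ell^k\gamma=0$. Since $k\le n-2(p-1)$, hard Lefschetz for $Y$ gives $\gamma=0$.
\end{proof}

\begin{cor}\label{cor:core}
$Pos(\Lb)$ implies $HR(\Lb)$.
\end{cor}

\begin{proof}
By Propositions \ref{prop:infinity} and \ref{prop:ray} and Lemma \ref{lem:family}, the operator $L=L_0$ satisfies hard Lefschetz and the Hodge--Riemann relations on $M$. Now apply Theorem \ref{thm:Ku}.
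\end{proof}

\section{Hard Lefschetz for toric schemes}\label{sec:HL}

It remains to prove $Pos(\Lb)$. We first explain the idea behind \eqref{eq:minors}. A convex function lies above its tangent at any point, and we use the tangents of $F$ at diagonal matrices. The squaring map shows that the constant terms of these tangents are non-negative. We then move the point of tangency to infinity in the direction of steepest descent. In the limit, the tangent becomes a combination of logarithms of principal minors. The coefficients are non-negative because the minors are ordered by the size of the gradient itself. The resulting flag plays the role of Kempf's optimal destabilizing flag \cite{Ke}; compare also \cite{KLM}.

\subsection{Fubini--Study metrics}\label{sec:FS}
In \S\ref{sec:FS} and \S\ref{sec:square} we assume that $\LL=\mathcal O(D)$ for an ample torus-invariant divisor $D$, and we fix a primitive class $\alpha\ne0$. Let $A$ be the set of lattice points in the polytope of $D$. The monomials $\chi_v$, for $v\in A$, form an $\OK$-basis of $H^0(X,\LL)$, and they embed $Y$ in projective space.

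Let $\mathcal P$ be the set of positive definite hermitian matrices with rows and columns indexed by $A$. Each $G\in\mathcal P$ defines a metric on $\LL$ over $Y$, with K\"ahler curvature, by
\[
\|s\|_G^2=\frac{|s|^2}{\sum_{v,w}G_{vw}\chi_v\bar\chi_w}.
\]
We identify $\lambda\in\R^A$ with a diagonal matrix. Let $\Lb_\lambda$ denote $\LL$ with the metric $\|\cdot\|_{e^\lambda}$ at every place. Let $I$ be the function of Theorem \ref{thm:convex} for the curvature form of $\Lb_0$, and put
\[
u_G:=\log\frac{\sum_{v,w}G_{vw}\chi_v\bar\chi_w}{\sum_v|\chi_v|^2},\qquad F(G):=h(\alpha;\Lb_0)+I(u_G).
\]
The function $F$ is smooth on $\mathcal P$. If $\Lb$ has the metric $\|\cdot\|_{G^\sigma}$ at each place $\sigma$, then Proposition \ref{prop:change} gives
\begin{equation}\label{eq:average}
h(\alpha;\Lb)=\frac1{[K:\Q]}\sum_\sigma F(G^\sigma).
\end{equation}
In particular $F(e^\lambda)=h(\alpha;\Lb_\lambda)$.

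\begin{prop}\label{prop:F}
Put $q=kQ(\alpha)>0$. The function $F$ has the following properties.
\begin{enumerate}
\item[(a)] For $g$ invertible and $T$ hermitian, $t\mapsto F(ge^{tT}g^*)$ is convex.
\item[(b)] If $G\le G'$ then $F(G)\le F(G')$, and $F(e^cG)=F(G)+qc$ for $c\in\R$.
\item[(c)] At a diagonal matrix, the derivative of $F$ vanishes on all hermitian matrices with zero diagonal.
\item[(d)] $F(e^{2\lambda})\le2F(e^\lambda)$ for all $\lambda\in\R^A$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of (a), (b) and (c)]
In (a) we may assume that $T$ is diagonal, with entries $T_w$. Put $s_w=\sum_vg_{vw}\chi_v$. The form $\omega_0+dd^c\tilde u$ of Theorem \ref{thm:convex}(2) is locally
\[
dd^c\log\sum_w\bigl|e^{\tau T_w}s_w\bigr|^2,
\]
which is semipositive. This proves (a). Part (b) is Theorem \ref{thm:convex}(1).

If $G=e^\lambda$ is diagonal, its K\"ahler form is invariant under the compact torus. The torus acts trivially on cohomology, so the harmonic representative of $\alpha$ and the measure $\mu_{u_G}$ are invariant too. For $v\ne w$, the function $\chi_v\bar\chi_w/\sum_ze^{\lambda_z}|\chi_z|^2$ transforms by a non-trivial character, so its integral against $\mu_{u_G}$ is zero. Now (c) follows from \eqref{eq:dI}.
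\end{proof}

\subsection{The squaring map}\label{sec:square}
Here we prove Proposition \ref{prop:F}(d). The idea is Tate's: pull a metric back by an endomorphism and rescale. Some care is needed because the pulled back metric is not K\"ahler.

\begin{proof}[Proof of (d)]
Let $\varphi:X\to X$ be the extension of the squaring map of the torus. It has degree $2^n$ and acts on $H^p$ by $2^p$. There is an isomorphism $\varphi^*\LL\cong\LL^2$ under which $\varphi^*\chi_v=\chi_v^2$. Pullback by $\varphi$ is a ring endomorphism of $\CHh^*(X)_\R$, compatible with $a$, $\cl$, $\curv$ and $\widehat c_1$ \cite[\S4.4]{GS1}. By \eqref{eq:deg} it multiplies $\deg$ by $2^n$.

Let $\Lb'$ be $\LL$ with the smooth metric
\[
\|s\|'^2=\frac{|s|^2}{\bigl(\sum_ve^{2\lambda_v}|\chi_v|^4\bigr)^{1/2}}.
\]
Its Chern class is $L'=\frac12\varphi^*\widehat c_1(\Lb_{2\lambda})$, and its curvature $\omega'$ is semipositive. Since $(\sum y_v^2)^{1/2}\le\sum y_v$ for non-negative numbers $y_v$, we have
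\[
\Lb_\lambda=\Lb'(u)\qquad\text{with }u\ge0.
\]

Let $x$ be a lift of $\alpha$ with harmonic curvature for $\Lb_{2\lambda}$. Put $x'=2^{-p}\varphi^*x$ and $\theta'=\curv x'$. Then $\cl(x')=\alpha$ and $\theta'\omega'^k=0$. As $2p+k=n+1$, we have
\begin{equation}\label{eq:half}
(-1)^p\deg(x'^2L'^k)=2^{n-2p-k}F(e^{2\lambda})=\tfrac12F(e^{2\lambda}).
\end{equation}

For $0<t\le1$ the bundle $\Lb'(tu)$ is K\"ahler, with curvature $\omega_t=(1-t)\omega'+t\omega_1$. Write $L_t$ for its Chern class and $h_t$ for the height of $\alpha$. By Proposition \ref{prop:change} we have $h_t\le h_1=F(e^\lambda)$. It therefore suffices to show that $h_t$ converges to \eqref{eq:half} as $t\to0$.

Let $x_t$ be a lift of $\alpha$ with $\omega_t$-harmonic curvature $\theta_t$. Then $x_t-x'=a(\eta)$ for some $\eta$. Because $\theta_t\omega_t^k=0$ and $\theta'\omega'^k=0$, the rules \eqref{eq:rules} give
\[
x_t^2L_t^k=x_tx'L_t^k\qquad\text{and}\qquad x'^2L'^k=x_tx'L'^k.
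\]
Subtract these and take degrees. All places contribute equally, so
\begin{equation}\label{eq:twopoint}
h_t-\tfrac12F(e^{2\lambda})=(-1)^p\,t\int_Yu\,\theta_t\,\theta'\sum_{j=0}^{k-1}\omega'^j\omega_t^{k-1-j}.
\end{equation}

On the open torus $\varphi$ is a local isomorphism. Up to constants, $\theta'$ and $\omega'$ are pullbacks of a smooth form and a K\"ahler form on the compact manifold $Y$. So $|\theta'|_{\omega'}$ is bounded on the open torus. For $t\le\frac12$ we have $\omega'\le2\omega_t$, and hence $|\theta'|_{\omega_t}$ and $|\omega'|_{\omega_t}$ are bounded independently of $t$. Thus the integral in \eqref{eq:twopoint} is at most
\[
C\int_Y|\theta_t|_{\omega_t}\,\omega_t^n
\]
in absolute value, with $C$ independent of $t$. By \eqref{eq:ptheta}, the integral $\int_Y|\theta_t|^2_{\omega_t}\omega_t^n$ is a fixed multiple of $Q(\alpha)$. The volume $\int_Y\omega_t^n$ is also constant. By the Cauchy--Schwarz inequality, \eqref{eq:twopoint} is $O(t)$.
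\end{proof}

\subsection{Convex functions on positive matrices}
For $B\subset A$, let $G_B$ denote the principal submatrix of $G$ indexed by $B$.

\begin{prop}\label{prop:minors}
Let $F$ be any smooth function on $\mathcal P$ with properties \textup{(a)--(d)} of Proposition \ref{prop:F}. Then there are subsets $B_1\subset\dots\subset B_r=A$ and numbers $c_1,\dots,c_r\ge0$ such that
\[
F(G)\ge\sum_{j=1}^rc_j\log\det G_{B_j}\qquad\text{for all }G\in\mathcal P.
\]
\end{prop}

\begin{proof}
We will often use the following consequence of (b):
\begin{equation}\label{eq:lip}
e^{-c}G\le G'\le e^cG\quad\Longrightarrow\quad|F(G)-F(G')|\le qc.
\end{equation}
Put $\Phi(\lambda)=F(e^\lambda)$. This is a convex function on $\R^A$. By (b), its gradient has non-negative entries with sum $q$.

\emph{Step 1: tangents at diagonal matrices.} By (d) and convexity,
\[
\Phi(\lambda)\ge\Phi(2\lambda)-\Phi(\lambda)\ge\langle\nabla\Phi(\lambda),\lambda\rangle.
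\]
Given $G\in\mathcal P$, put $T=\log(e^{-\lambda/2}Ge^{-\lambda/2})$. The path $e^{\lambda/2}e^{tT}e^{\lambda/2}$ runs from $e^\lambda$ at $t=0$ to $G$ at $t=1$. By (c), the derivative of $F$ along it at $t=0$ is $\Tr(\nabla\Phi(\lambda)\,T)$. So (a) gives $F(G)\ge\Phi(\lambda)+\Tr(\nabla\Phi(\lambda)\,T)$. Combining the two inequalities, we obtain
\begin{equation}\label{eq:tangent}
F(G)\ge\Tr\bigl(\nabla\Phi(\lambda)\,R_\lambda(G)\bigr),\qquad R_\lambda(G):=\lambda+\log(e^{-\lambda/2}Ge^{-\lambda/2}).
\end{equation}
The logarithm is operator monotone. Hence $e^{-c}\le G\le e^c$ implies $-c\le R_\lambda(G)\le c$. In particular, for fixed $G$ the matrices $R_\lambda(G)$ are bounded independently of $\lambda$.

\emph{Step 2: the direction of steepest descent.} For $t>0$, let $\lambda_t$ minimize $\Phi(\lambda)+|\lambda|^2/2t$. It exists because $\Phi$ is Lipschitz. Then
\[
f_t:=\nabla\Phi(\lambda_t)=-\lambda_t/t.
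\]
The vectors $f_t$ lie in a compact simplex. Fix a sequence $t\to\infty$ along which $f_t$ converges, and call the limit $f$. Its entries are non-negative. Convexity gives $\Phi(0)\ge\Phi(-tf_t)+t|f_t|^2$. Together with \eqref{eq:lip}, this shows that along our sequence
\begin{equation}\label{eq:slope}
\Phi(-tf)\le-t|f|^2+o(t).
\end{equation}

Let $b_1>\dots>b_r$ be the distinct entries of $f$, and put $b_{r+1}=0$. Define
\[
B_j:=\{v\in A:f_v\ge b_j\},\qquad c_j:=b_j-b_{j+1}\ge0.
\]
We divide matrices into blocks according to the level sets of $f$, in decreasing order.

\emph{Step 3: block diagonal matrices.} Suppose that $G$ is block diagonal. Then so is $R_\lambda(G)$, and the trace of each of its blocks is the logarithm of the determinant of the corresponding block of $G$. Since $f$ is scalar on each block, $\Tr(fR_\lambda(G))=\Tr(f\log G)$ for every $\lambda$. Now put $\lambda=\lambda_t$ in \eqref{eq:tangent}. The matrices $R_{\lambda_t}(G)$ are bounded and $f_t\to f$, so in the limit
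\begin{equation}\label{eq:block}
F(G)\ge\Tr(f\log G).
\end{equation}

\emph{Step 4: general matrices.} Write $G=NG_0N^*$, where $G_0$ is block diagonal and $N$ is block lower triangular with identity blocks on the diagonal. Then $\det G_{B_j}$ is the product of the determinants of the first $j$ blocks of $G_0$. Therefore
\begin{equation}\label{eq:abel}
\Tr(f\log G_0)=\sum_jc_j\log\det G_{B_j}.
\end{equation}
Consider the path $G_t=NG_0e^{-tf}N^*$, which starts at $G$. As $f$ commutes with $G_0$, this path has the form allowed in (a). Hence
\[
\psi(t):=F(G_t)+t|f|^2
\]
is convex. We can also write
\[
G_t=e^{-tf/2}\,N_tG_0N_t^*\,e^{-tf/2},\qquad N_t:=e^{tf/2}Ne^{-tf/2}.
\]
An off-diagonal entry $N_{vw}$ can be non-zero only if $f_v<f_w$. So $N_t$ tends to the identity as $t\to\infty$. By \eqref{eq:lip},
\[
F(G_t)=F(G_0e^{-tf})+o(1)=\Phi(-tf)+O(1).
\]
By \eqref{eq:slope} we have $\psi(t)\le o(t)$ along a sequence $t\to\infty$. A convex function with this property is non-increasing. On the other hand, \eqref{eq:block} applied to $G_0e^{-tf}$ gives $\psi(t)\ge\Tr(f\log G_0)+o(1)$. Thus
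\[
F(G)=\psi(0)\ge\Tr(f\log G_0),
\]
and \eqref{eq:abel} completes the proof.
\end{proof}

\subsection{Proof of hard Lefschetz}
We can now use the integrality of the sections.

\begin{prop}\label{prop:basis}
Let $\LL=\mathcal O(D)$ be as in \S\ref{sec:FS}, and let $s_1,\dots,s_N\in H^0(X,\LL)$ be a $K$-basis of $H^0(X_K,\LL)$. Give $\LL$ the metric $\|s\|^2=|s|^2/\sum_i|s_i|^2$ at every place. Then $h(\alpha;\Lb)\ge0$ for every primitive $\alpha$.
\end{prop}

\begin{proof}
Write $s_i=\sum_vz_{iv}\chi_v$. The matrix $z$ has entries in $\OK$ and is invertible over $K$. The metric at the place $\sigma$ is $\|\cdot\|_{G^\sigma}$, where
\[
G^\sigma_{vw}=\sum_i\sigma(z_{iv})\overline{\sigma(z_{iw})}.
\]
Let $B\subset A$ be non-empty. The columns of $z$ indexed by $B$ are linearly independent, so they have a non-zero maximal minor $\Delta\in\OK$. By the Cauchy--Binet formula, $\det G_B^\sigma\ge|\sigma(\Delta)|^2$. Hence
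\[
\sum_\sigma\log\det G^\sigma_B\ge2\log|N_{K/\Q}(\Delta)|\ge0.
\]
The sets $B_j$ and numbers $c_j$ of Proposition \ref{prop:minors} depend only on $F$, which is the same at every place. The result follows from \eqref{eq:average}.
\end{proof}

\begin{thm}\label{thm:pos}
If $\Lb$ is a polarization of $X$, then $Pos(\Lb)$ holds.
\end{thm}

\begin{proof}
Let $\alpha\ne0$ be primitive. By \eqref{eq:scale} we may replace $\Lb$ by a power. Since the class group of $K$ is finite, we may thus assume that $\LL=\mathcal O(D)$ with $D$ invariant. We may also assume that $\LL$ itself has sections $s_1,\dots,s_r$ of norm at most $1$ with no common zero on $X_K$.

We first show that $h(\alpha;\Lb)\ge0$. As $\LL$ is ample, the ring $\bigoplus_mH^0(X_K,\LL^m)$ is a finite module over $K[s_1,\dots,s_r]$. Choose finitely many homogeneous generators which are integral sections, and let $C$ bound their norms. For each $m$, the space $H^0(X_K,\LL^m)$ has a basis $s_1',\dots,s'_{N_m}$ in which each element is a generator times a monomial in the $s_i$. These are integral sections of norm at most $C$.

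Let $\Lb_m'$ be $\LL^m$ with the metric attached to this basis in Proposition \ref{prop:basis}. Then
\[
\Lb^m=\Lb'_m(u),\qquad u=-\log\sum_i\|s_i'\|^2\ge-\log(C^2N_m).
\]
When $\LL$ is replaced by $\LL^m$, the form $Q$ is multiplied by $m^{k-1}$. So Propositions \ref{prop:change} and \ref{prop:basis} and \eqref{eq:scale} give
\[
m^kh(\alpha;\Lb)\ge-km^{k-1}Q(\alpha)\log(C^2N_m).
\]
Since $N_m=O(m^n)$, we may divide by $m^k$ and let $m\to\infty$ to get $h(\alpha;\Lb)\ge0$. This holds for every polarization.

To make the inequality strict, put $\rho=\prod_i(1-\|s_i\|^2)\ge0$. If $\|s_i\|$ were equal to $1$ on an open set, the curvature would vanish there. Hence $\rho>0$ on a dense open set. For small $\delta\in(0,1]$ the bundle $\Lb(-\delta\rho)$ is K\"ahler. For its metric, the squared norm of $s_i$ is
\[
\|s_i\|^2e^{\delta\rho}\le\|s_i\|^2e^{1-\|s_i\|^2}\le1.
\]
So $\Lb(-\delta\rho)$ is again a polarization. By Proposition \ref{prop:change} and the first part of the proof,
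\[
h(\alpha;\Lb)>h(\alpha;\Lb(-\delta\rho))\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:HL} and \ref{thm:HR}]
Combine Theorem \ref{thm:pos} with Corollary \ref{cor:core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Let $c<e(\Lb)$. For the K\"ahler bundle $\Lb(-c)$, the heights of all algebraic points are at least $e(\Lb)-c>0$. By Zhang's theorem on successive minima, every horizontal subvariety then has positive height. By his arithmetic Nakai--Moishezon criterion, $\Lb(-c)$ is arithmetically ample \cite[\S\S4--5]{Z1}. Theorem \ref{thm:pos} and \eqref{eq:scale} give $h(\alpha;\Lb)\ge ckQ(\alpha)$. Now let $c$ tend to $e(\Lb)$.
\end{proof}

\end{document}
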